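# Serre's bound for thin sets in projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every thin subset of $\mathbb P^n(\mathbb Q)$ has $O(X^n(\log X)^\gamma)$ points of height at most $X$. This answers a question of Serre that was open for covers of degree two and three. We also prove that any set omitting a fixed positive proportion of $\mathbb P^n(\mathbb F_p)$, for a positive density of primes $p$, has $O(X^{n+\varepsilon})$ such points.

## 1. Introduction

The height of a point of $\mathbb P^n(\mathbb Q)$ is the Euclidean norm $|x|$ of a primitive integer representative. Let $N(\mathcal A,X)$ count the points of $\mathcal A\subset\mathbb P^n(\mathbb Q)$ of height at most $X$.

A set is *thin* if it lies in a finite union of proper subvarieties and of sets $\pi(V(\mathbb Q))$, where $V$ is integral and $\pi:V\to\mathbb P^n$ is dominant and generically finite of degree $d\ge2$. Serre [17, p. 178] asked whether every thin set satisfies
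$$N(\mathcal A,X)\ll_{\mathcal A}X^n(\log X)^{\gamma}\qquad(X\ge2)\tag{1}$$
for some $\gamma$. See [2] for a recent survey.

**Previous results.** The large sieve gives the exponent $n+\frac12$ (Cohen and Serre, see [17, Ch. 13]). The case $n=1$ is in [17, §9.7]. The best general result is due to Buggenhout, Cluckers, Salberger, Santens and Vermeulen [5]:
$$N(\pi(V(\mathbb Q)),X)\ll_\pi\begin{cases}X^n&d\ge5,\\ X^n(\log X)^{O(1)}&d=4,\\ X^{n-1+2/\sqrt d}(\log X)^{O(1)}&d=2,3.\end{cases}$$
For $d=2,3$, better exponents were known in special cases:

- Broberg [3] obtained $2+\varepsilon$ for $n=2$, $d\geq3$.
- Heath-Brown and Pierce [11] obtained Serre's bound for smooth cyclic covers with $n\ge10$.
- Bonolis, Pierce and Woo [1] obtained $n+\frac1{n+2}+\varepsilon$ under a nondegeneracy hypothesis.
- Ghosh, Kumar, Mallesham and Singh [8] obtained $2+\frac1{10}+\varepsilon$ for del Pezzo surfaces of degree two.

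**New results.** We answer Serre's question over $\mathbb Q$ in all degrees and dimensions.

**Theorem 1.** *Let $V$ be an integral variety over $\mathbb Q$, and let $\pi:V\to\mathbb P^n$ be dominant and generically finite of degree $d\ge2$. There is $\gamma=\gamma(n,d)$ such that*
$$N(\pi(V(\mathbb Q)),X)\ll_\pi X^n(\log X)^\gamma\qquad(X\ge2).$$
*Hence (1) holds for every thin subset of $\mathbb P^n(\mathbb Q)$.*

The new cases are $d=2$ and $d=3$. We do not optimise $\gamma$. Some logarithm is needed: for $n\ge2$, there are $\gg X^n\log X$ points with $x_0x_1$ a square.

For example, every del Pezzo surface of degree two over $\mathbb Q$ has $O(X^2(\log X)^\gamma)$ rational points of anticanonical height at most $X$. By linear projection, a fixed integral cubic hypersurface of dimension $n$ has $O(X^n(\log X)^\gamma)$ points. For cubics the general bound was $X^{n+\varepsilon}$, due to Salberger [16]; the preprint [13] gives a uniform version of that bound.

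The exponent $n$ comes from a sieve theorem that involves no geometry.

**Theorem 2.** *Let $\mathcal P$ be a set of primes of positive natural density, and let $\delta,\varepsilon>0$. Suppose that for every $p\in\mathcal P$ the reduction of $\mathcal A\subset\mathbb P^n(\mathbb Q)$ has at most $(1-\delta)\#\mathbb P^n(\mathbb F_p)$ elements. Then*
$$N(\mathcal A,X)\ll_{n,\mathcal P,\delta,\varepsilon}X^{n+\varepsilon}.$$

A hyperplane shows that $n$ is optimal. The classical large sieve gives $n+\frac12$.

**Method.** Our argument shares features with the strategy of Browning and Heath-Brown [4] for quadric surfaces. They replace points $x$ by hyperplanes $c\cdot x=0$ and weight each section by a product of local factors. They then average over $c$ in the manner of Shiu, keeping only as many prime factors as the range of $c$ supports.

We also pass to hyperplanes, but for sieve weights, using Poisson summation where they use Siegel's lemma. The local factors become averages over hyperplane sections modulo $p$. They are therefore bounded, and prime factors can again be discarded. Moreover, the passage to hyperplanes is now reversible. We alternate between $\mathbb P^n$ and its dual, shortening the sum at each step.

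The iteration is modelled on Heath-Brown's quadratic large sieve [10], J.-J. Huang's duality argument [12] and Young's large sieve [19]. The moduli in §6 are modelled on the support of the beta sieve [7].

We write $e(t)=e^{2\pi it}$ and $\ell=\log X$, and we assume throughout that $X$ is large.

## 2. From points to hyperplanes and back

### Local factors

Let $\mathcal P$ be a set of primes. For $p\in\mathcal P$, let $f_p:\mathbb P^n(\mathbb F_p)\to[-\frac12,\frac12]$ have sum zero. We regard $f_p$ as a function on $\mathbb F_p^{n+1}$ with $f_p(0)=0$, and hence as a function on $\mathbb Z^{n+1}$.

If a real function $\phi$ on $\mathbb F_p^{n+1}$ is invariant under $\mathbb F_p^\times$, then averaging over scalars gives
$$\hat\phi(c):=\sum_x\phi(x)e(c\cdot x/p)=\frac1{p-1}\Big(p\sum_{c\cdot x=0}\phi(x)-\sum_x\phi(x)\Big).\tag{2}$$
So $\hat\phi$ is also real and invariant. The sign $+$ will refer to points and the sign $-$ to hyperplanes. Put $n_+=n$, $n_-=1$, and
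$$f_p^+=f_p,\qquad f_p^-=p^{-n}\hat f_p,\qquad u_p^\mp=p^{-n_\pm-1}\widehat{(f_p^\pm)^2}.$$
For $c\ne0$, let $H_c$ be the hyperplane $c\cdot x=0$. Then (2) gives
$$f_p^-(c)=p^{1-n}\sum_{x\in H_c(\mathbb F_p)}f_p(x).\tag{3}$$
By (3), Fourier inversion and Parseval's identity, we have for both signs
$$\widehat{f_p^\pm}=p^{n_\pm}f_p^\mp,\quad f_p^\pm(0)=0,\quad|f_p^\pm|\le1,\quad\sum_xf_p^\pm(x)^2\le p^{n_\pm+1},\quad|u_p^\pm|\le1.\tag{4}$$
Quantities indexed by primes are extended multiplicatively to squarefree indices. For example, $f_q^\pm=\prod_{p\mid q}f_p^\pm$.

### Amplifiers

Let $\mathcal P_m=\mathcal P\cap(2^{m-1},2^m]$. A *type* is a finite set $I$ of positive integers, and its *norm* is $\|I\|=\prod_{m\in I}2^m$. Let $\mathcal Q(I)$ be the set of products $\prod_{m\in I}p_m$ with $p_m\in\mathcal P_m$. These sets are disjoint for distinct types, and $\mathcal Q(I)\subset[2^{-\#I}\|I\|,\|I\|]$.

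Fix a family $\mathcal I$ of types that is closed under taking subsets. Suppose that $\#I\le k$ and $\|I\|\le T$ for all $I\in\mathcal I$, where $k\geq 1$. A *level* is a power of two in $[1,T]$. An *amplifier of level $Q$* is a function
$$\Lambda^\pm=\frac1Q\sum_{I\in\mathcal I,\ \|I\|=Q}b_IF_I^\pm,\qquad F_I^\pm=\prod_{m\in I}\sum_{p\in\mathcal P_m}\alpha_pf_p^\pm,$$
where $b_I$ and $\alpha_p$ are complex numbers of modulus at most $1$. Note that $|\Lambda^\pm|\le1$. Define
$$M^\pm(B,Q)=B^{-n_\pm}\sup_{\Lambda\text{ of level }Q}\ \sum_{0<|x|\le B}|\Lambda^\pm(x)|^2,\qquad\mu^\pm(B)=\max_{Q\ge B}M^\pm(B,Q).$$
Here $x$ runs over all integer vectors, primitive or not. Both quantities vanish for $B<1$, and trivially $\mu^\pm(B)\ll_nB^n$. Finally put
$$U_J^\pm=\sum_{g\in\mathcal Q(J)}|u_g^\pm|\le\#\mathcal Q(J).$$
We will use the elementary bounds
$$\sum_{J\in\mathcal I}\frac{\#\mathcal Q(J)}{\|J\|}\le1+\log T,\qquad\sum_J\|J\|^{-\sigma}\le\prod_{m\ge1}(1+2^{-m\sigma})\ll_\sigma1\quad(\sigma>0).\tag{5}$$

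**Lemma 3 (duality).** *There is $A=A(n)$ with the following property. Let $B\ge1$, let $Q$ be a level, and put $C_J=Q^2/(B\|J\|)$. Then*
$$M^\pm(B,Q)\le A^k\bigg(\Big(\frac BQ\Big)^{n_\mp}+\sum_{\substack{J\in\mathcal I\\ \|J\|\le Q}}\frac{C_J^{-n_\mp}}{\|J\|}\sup_\Lambda\sum_{0<|c|\le C_J}U_J^\mp(c)|\Lambda^\mp(c)|^2\bigg),$$
*where the supremum is over amplifiers of level $Q/\|J\|$.*

*Proof.* Fix a Schwartz function $w\ge0$ on $\mathbb R^{n+1}$ such that $w\ge1$ on the unit ball and $\hat w$ is supported in the unit ball. Expand $\sum_xw(x/B)|\Lambda^\pm(x)|^2$ as a sum over $q\in\mathcal Q(I)$ and $q'\in\mathcal Q(I')$.

Write $g=(q,q')$, $q=gq_1$, $q'=gq_2$ and $r=gq_1q_2$. Apply Poisson summation modulo $r$. The unit multipliers from the Chinese remainder theorem disappear by scale invariance. So (4) gives
$$B^{-n_\pm}\sum_xw(x/B)f_q^\pm(x)f_{q'}^\pm(x)=g\Big(\frac Br\Big)^{n_\mp}\sum_c\hat w\Big(\frac{Bc}r\Big)u_g^\mp(c)f_{q_1}^\mp(c)f_{q_2}^\mp(c).$$

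The term $c=0$ vanishes unless $q=q'$. There are at most $Q$ such pairs, with $2^{-k}Q\le q\le Q$. Including the factor $Q^{-2}$, they contribute $O_n((2^kB/Q)^{n_\mp})$.

For $c\ne0$, fix the type $J$ of $g$. The sum then runs over $g\in\mathcal Q(J)$, over $I,I'\supset J$, and over coprime $q_1\in\mathcal Q(I\setminus J)$ and $q_2\in\mathcal Q(I'\setminus J)$. There is no further condition involving $g$.

Since $r$ has at most $2k$ prime factors, we have $r=BC_Je^{-v}$ with $0\le v\le2k$. Thus only $|c|\le C_J$ occurs, and
$$(B/r)^{n_\mp}\hat w(Bc/r)=C_J^{-n_\mp}\,e^{n_\mp v}\hat w(e^vc/C_J).$$
Multiply the function of $v$ on the right by a smooth cutoff that equals $1$ on $[0,2k]$ and is supported in $[-1,2k+1]$. Fourier inversion and two integrations by parts give
$$(B/r)^{n_\mp}\hat w(Bc/r)=C_J^{-n_\mp}\int_{\mathbb R}\kappa_{c,J}(s)r^{is}\,ds,\qquad|\kappa_{c,J}(s)|\le\frac{e^{O_n(k)}}{1+s^2}.$$
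The sum over $g$ now separates, and it has modulus at most $\|J\|U_J^\mp(c)$.

To separate $q_1$ from $q_2$, let $\epsilon_p$ be independent and uniform on $\{0,1\}$. Then
$$1_{(q_1,q_2)=1}=2^{\#(I\setminus J)+\#(I'\setminus J)}\ \mathbb E\prod_{p\mid q_1}\epsilon_p\prod_{p\mid q_2}(1-\epsilon_p).$$
So the sum over $I,I',q_1,q_2$ equals $4^k(Q/\|J\|)^2\,\mathbb E\,\Lambda_1^\mp(c)\Lambda_2^\mp(c)$. Here $\Lambda_1$ and $\Lambda_2$ are amplifiers of level $Q/\|J\|$ that do not depend on $c$. Their prime coefficients are $\alpha_p\epsilon_pp^{is}$ and $\bar\alpha_p(1-\epsilon_p)p^{is}$.

Now use $2|\Lambda_1\Lambda_2|\le|\Lambda_1|^2+|\Lambda_2|^2$ and $Q^{-2}\|J\|(Q/\|J\|)^2=\|J\|^{-1}$. ∎

If $Q\le B$, the new level $Q/\|J\|$ is at least the new length $C_J$. The next lemma reduces the level so that we can apply duality again.

**Lemma 4 (discarding primes).** *Let $\Lambda^\pm$ have level $Q$. For each $I\in\mathcal I$ of norm $Q$, choose a subset $J(I)\subset I$. Then*
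$$\Lambda^\pm=\sum_J\frac{F_J^\pm}{\|J\|}\Lambda_J^\pm,\tag{6}$$
*where $J$ runs over the chosen subsets and $\Lambda_J^\pm$ is an amplifier of level $Q/\|J\|$. For every finite set $E$ of integer vectors,*
$$\sum_{x\in E}|\Lambda^\pm(x)|^2\le(1+\log T)^2\max_J\sum_{x\in E}|\Lambda_J^\pm(x)|^2.\tag{7}$$

*Proof.* Take $\Lambda_J^\pm=\frac{\|J\|}Q\sum_{I:J(I)=J}b_IF^\pm_{I\setminus J}$. Then (7) follows from Minkowski's inequality, the bound $|F_J^\pm|\le\#\mathcal Q(J)$, and (5). ∎

## 3. Proof of Theorem 2

Let $D_p\subset\mathbb P^n(\mathbb F_p)$ be the set of omitted classes, and let $\delta_p\ge\delta$ be its density. Take $f_p=\frac12(\delta_p-1_{D_p})$, so that $f_p\ge\delta/2$ on $\mathcal A$.

Fix $k$. Implied constants in this section may depend on it. Put
$$m_0=\lceil k^{-1}\log_2X\rceil,\quad I_0=\{m_0+1,\dots,m_0+k\},\quad P=2^{m_0+k},\quad T=\|I_0\|.$$
Then $X\le T\le P^k\ll X$. Let $\mathcal I$ consist of the subsets of $I_0$.

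If $B\le P$, then $\mu^\pm(B)\ll P^n$. Suppose that $P<B\le X$. From any type of norm at least $B$, we can delete elements one at a time until its norm lies in $(B/P^2,B/P]$. Apply (7), and then Lemma 3 with $U_J^\mp\le\|J\|$. This gives
$$\mu^\pm(B)\ll\ell^2\Big(P^{2n}+\sup_{C\le B/P^2}\mu^\mp(C)\Big).$$
After at most $k$ iterations we obtain $\mu^+(X)\ll\ell^{2k}P^{2n}$.

The amplifier $\|I_0\|^{-1}F^+_{I_0}$ with all $\alpha_p=1$ has level at least $X$. It is $\gg\ell^{-k}$ at primitive representatives of points of $\mathcal A$, since $\#\mathcal P_m\gg2^m/m$ for large $m$. Therefore
$$N(\mathcal A,X)\ll\ell^{2k}X^n\mu^+(X)\ll X^{n+2n/k}\ell^{4k}.$$
Take $k>2n/\varepsilon$. ∎

To replace $X^\varepsilon$ by a power of $\log X$, we will make the iteration a contraction. For a cover, discarding primes on the dual side gives a saving outside a set of hyperplanes of dimension at most one. That set may contain lines, and these need a separate estimate.

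## 4. A large sieve on the projective line

The following is a variant of Young's large sieve for rationals [19], with only a logarithmic loss. The proof uses a positive form of the delta symbol of Duke, Friedlander and Iwaniec [6].

**Proposition 5.** *For each prime $p$, let $\phi_p:\mathbb P^1(\mathbb F_p)\to[-1,1]$ have sum zero. Let $Q\ge2$, and let $b_q$ be complex numbers supported on squarefree $q\le Q$. Then, with an absolute implied constant,*
$$\sum_{x\in\mathbb P^1(\mathbb Q),\ |x|\le Q}\Big|\sum_qb_q\phi_q(x)\Big|^2\ll Q^2(\log Q)^2\sum_q|b_q|^2.$$

*Proof.* **Step 1: a positive weight.** For $t>0$ put
$$\psi(t)=(1+t^2)^{-3/2}-2\pi e^{-2\pi t},\qquad\Phi(t)=\sum_{j\ge1}\psi(jt).$$
We claim that
$$\Phi(t)\asymp(1+t)^{-3},\qquad t|\Phi'(t)|+t^2|\Phi''(t)|\ll\Phi(t).\tag{8}$$
For $i=0,1,2$, the function $t^i\psi^{(i)}(t)$ is $O((1+t)^{-3})$, has bounded variation, and has integral zero on $(0,\infty)$. Comparing sums with integrals for $t\le1$, and summing directly for $t>1$, gives $t^i\Phi^{(i)}(t)\ll(1+t)^{-3}$.

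For $t\ge\frac12$ we have $\psi(t)\ge\frac12(1+t^2)^{-3/2}$. For $t\le\frac12$ we have
$$\Phi(t)\ge\frac1t-1-\frac{2\pi}{e^{2\pi t}-1}\ge\frac\pi{1+\pi t}-1>\frac15.$$
This proves (8).

On $\mathbb R^2$, the functions $(1+|z|^2)^{-3/2}$ and $2\pi e^{-2\pi|z|}$ are Fourier transforms of each other. A planar lattice of covolume $1$ is a rotation of its dual. Hence Poisson summation on such a lattice gives
$$\sum_{z\text{ primitive}}\Phi(|z|)=\sum_{z\ne0}\psi(|z|)=2\pi-1.$$
Apply this to the lattice $\{(q/Q,\,Q(qt-j)):q,j\in\mathbb Z\}$. Multiply by $e(\Delta t)$, where $\Delta\in\mathbb Z$, and integrate over $0\le t\le1$. Writing $c_q$ for the Ramanujan sum, we obtain
$$\sum_{q\ge1}c_q(\Delta)\int_{\mathbb R}\Phi\Big(q\sqrt{Q^{-2}+Q^2\xi^2}\Big)e(\Delta\xi)\,d\xi=\Big(\pi-\tfrac12-\Phi(Q)\Big)1_{\Delta=0}.\tag{9}$$

**Step 2: positive kernels.** Let $\rho\le\frac12$ be a small positive absolute constant. Split the points into $O_\rho(\log Q)$ classes. After possibly swapping coordinates, each class consists of primitive vectors with
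$$|x_1|\le x_2=He^{v_x},\qquad0\le v_x\le\rho,$$
for some $H\in[1,Q]$. By duality of operator norms, it suffices to prove for each class that
$$\sum_{q\le Q\text{ squarefree}}\Big|\sum_xa_x\phi_q(x)\Big|^2\ll Q^2\log Q\,\|a\|_2^2.\tag{10}$$

For $x,y$ in the class, put $\Delta=x_1y_2-x_2y_1$ and
$$K_q(x,y)=c_q(\Delta)\prod_{p\le Q^3}\Big(1+\frac{1_{p\mid\Delta}}{p-1}\Big).$$
Write $K\succeq K'$ if $K-K'$ is a positive semidefinite matrix. Note that $p^j\mid\Delta$ means $x=y$ in $\mathbb P^1(\mathbb Z/p^j)$. For $q\le Q^3$, the kernel $K_q$ is the entrywise product of the following factors over $p\le Q^3$.

- If $p\nmid q$, the factor is $1+1_{p\mid\Delta}/(p-1)\succeq1$.
- If $p\,\|\,q$, it is $(p+1)1_{p\mid\Delta}-1\succeq\phi_p(x)\phi_p(y)$. This is Cauchy's inequality, since $\phi_p$ has sum zero.
- If $p^j\,\|\,q$ with $j\ge2$, it is $\frac p{p-1}\big(p^j1_{p^j\mid\Delta}-p^{j-1}1_{p^{j-1}\mid\Delta}\big)\succeq0$, since each class modulo $p^{j-1}$ has $p$ lifts.

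By the Schur product theorem, $K_q\succeq0$ for $q\le Q^3$, and $K_q\succeq\phi_q(x)\phi_q(y)$ for squarefree $q\le Q$.

Put $\tau_x=x_1/x_2$, $\lambda=H^2/Q^2$, and
$$K_{q,\nu}(x,y)=K_q(x,y)e(\nu(\tau_x-\tau_y)),\qquad h_{q,\nu}(v)=\Phi\Big(\frac qQ\sqrt{1+\nu^2\lambda^{-2}e^{-2v}}\Big).$$
Substitute $\xi=\nu/(x_2y_2)$ in (9). By Mertens' theorem, the matrix
$$\sum_{q\ge1}\int h_{q,\nu}(v_x+v_y)K_{q,\nu}(x,y)\,d\nu$$
is diagonal with entries $O(H^2\log Q)$.

We have $|K_q|\ll q\log Q$ and $\int h_{q,\nu}(v_x+v_y)\,d\nu\ll(Q/q)^3$. So the terms $q>Q^3$ contribute $O(\log Q)$ to each entry. The class has $O(H^2)$ points. Hence the matrix $\mathcal K$ formed by the terms $q\le Q^3$ has operator norm $O(H^2\log Q)$.

**Step 3: perturbation.** Let $\mathcal K_0\succeq0$ be obtained from $\mathcal K$ by replacing $h_{q,\nu}(v_x+v_y)$ by $h_{q,\nu}(0)$. By (8), each $h=h_{q,\nu}$ satisfies $|h'|+|h''|\ll h(0)$ on $[0,1]$. Also
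$$h(v_x+v_y)-h(0)=\int_0^\rho h'(s)(1_{v_x>s}+1_{v_y>s})\,ds+\int_0^\rho\!\!\int_0^\rho h''(s+s')1_{v_x>s}1_{v_y>s'}\,ds\,ds'.$$
Multiplication by an indicator function does not increase $\|a\|_2$. So Cauchy's inequality for the semidefinite forms $K_{q,\nu}$ gives $\|\mathcal K-\mathcal K_0\|\ll\rho\|\mathcal K_0\|$. For small enough $\rho$, it follows that $\|\mathcal K_0\|\ll H^2\log Q$.

Let $S_q(\nu)=\sum_xa_x\phi_q(x)e(\nu\tau_x)$. We have $h_{q,\nu}(0)\gg1$ for $q\le Q$ and $0\le\nu\le\lambda$. By positivity,
$$\sum_{q\le Q\text{ squarefree}}\int_0^\lambda|S_q(\nu)|^2\,d\nu\ll H^2\log Q\,\|a\|_2^2.$$
The same bound holds for $S_q'$, since $|\tau_x|\le1$. Now (10) follows from
$$|S_q(0)|^2\le2\lambda^{-1}\int_0^\lambda|S_q|^2+2\lambda\int_0^\lambda|S_q'|^2.\qquad∎$$

## 5. The local factors of a cover

Let $\pi$ be as in Theorem 1. We may assume $n\ge2$. A nonzero polynomial in $n+1$ variables has $O(X^n)$ integer zeros with $|x|\le X$, so proper closed subsets of $\mathbb P^n$ may be ignored.

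If $V$ is not geometrically integral, then $V(\mathbb Q)$ is not Zariski dense and we are done. So we may assume that $V$ is geometrically integral and finite étale over a dense open set $U\subset\mathbb P^n$.

**Proposition 6.** *After shrinking $U$ and $V$, there exist a set $\mathcal P$ of primes of density at least $1/d!$, functions $f_p$ as in §2, a closed subset $Z$ of the dual projective space over $\mathbb Q$ with $\dim Z\le1$, and a nonzero polynomial $\Xi_0$, with the following properties.*

*Here $x,c$ are nonzero integer vectors of norm at most $X$, and "almost all $p$" means all but $O_\pi(\log X)$ primes of $\mathcal P$.*

*(a) If $x$ is primitive and $[x]\in\pi(V(\mathbb Q))$, then $f_p(x)\ge0$ for all $p\in\mathcal P$, and $f_p(x)\ge1/(4\,d!)$ for almost all $p$.*

*(b) If $[c]\notin Z$, then $f_p^-(c)\ll_\pi p^{-1/2}$ for almost all $p$.*

*(c) We have $u_p^-(c)\ll p^{-1}$ for almost all $p$. If $\Xi_0(x)\ne0$, then $u_p^+(x)\ll_\pi p^{-1}$ for almost all $p$.*

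*(d) For all $p\in\mathcal P$, the function $f_p^-$ has sum zero on the reduction of each $\mathbb Q$-line in $Z$.*

*Proof.* Let $W\to U$ be the Galois closure of $V\to U$, and let $L$ be its field of constants. Then $[L:\mathbb Q]\le d!$, and $W$ is geometrically irreducible over $L$. The group $G$ of $W\to U_L$ permutes the $d$ sheets transitively. By Jordan's theorem, a proportion $\delta\ge1/d!$ of its elements fix no sheet.

Call a linear subspace *good* if its inverse image in $W$ is geometrically irreducible, and in particular nonempty. We use two forms of Bertini's theorem.

- A general line is good [14, Théorème 6.3, applied repeatedly].
- Poonen and Slavov [15] prove the following. Suppose $W$ is geometrically irreducible and the nonempty fibres of $\varphi:W\to\mathbb P^n$ all have the same dimension. Then the hyperplanes whose inverse image is not geometrically irreducible form a constructible set of dimension at most $\operatorname{codim}\varphi(W)+1$.

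In our case this dimension is at most $1$. Let $Z$ be the union of the Galois conjugates of the closure of this set.

Each of the finitely many $\mathbb Q$-lines in $Z$ is a pencil of hyperplanes, whose base locus has codimension two. Remove these base loci from $U$. Good hyperplanes remain good, and a general line is still good.

Spread out the covers after inverting finitely many primes, keeping the model of $U$ disjoint from the closures of the base loci. Let $\mathcal P$ consist of the sufficiently large primes that split completely in $L$. For each $p\in\mathcal P$, reduce $W$ at one prime above $p$.

Geometric irreducibility of fibres is a constructible condition [9, 9.7.7]. So, after omitting finitely many primes, the following hold for all $p\in\mathcal P$.

- The whole space $\mathbb P^n$ is good modulo $p$.
- The hyperplane $H_c$ is good modulo $p$ unless $p$ divides the values at $c$ of all members of a fixed finite set of integer forms defining $Z$.
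- For a fixed nonzero integer polynomial $\Xi(x,z)$, the vectors $x,z$ span a good line modulo $p$ whenever $p\nmid\Xi(x,z)$.

Let $D_p=U(\mathbb F_p)\setminus\pi(V(\mathbb F_p))$. This is the set of points whose Frobenius fixes no sheet. For a good subspace $\Pi$ of dimension $j\ge1$, the geometric Chebotarev theorem gives
$$\#(\Pi\cap U)(\mathbb F_p)=p^j+O(p^{j-1/2}),\qquad\#(\Pi\cap D_p)=\delta p^j+O(p^{j-1/2}).$$
The constants are uniform in $p$ and $\Pi$. Indeed, each Frobenius class is counted by the points of a twist of the inverse image of $\Pi$. This twist is geometrically irreducible. Its compactly supported Betti numbers are those of the inverse image, which are bounded in our family of finite type. So Deligne's bound applies uniformly.

Put $\delta_p=\#D_p/\#U(\mathbb F_p)$ and
$$f_p=\tfrac12\big(\delta_p1_{U(\mathbb F_p)}-1_{D_p}\big).$$
Then $f_p$ has sum zero, and we may assume that $\delta_p\ge\delta/2$. For good $\Pi$ of dimension $j\geq 1$,
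$$\sum_{x\in\Pi(\mathbb F_p)}f_p(x)\ll p^{j-1/2}.\tag{11}$$

A nonzero value of a fixed integer polynomial at a vector of norm at most $X$ has $O(\log X)$ prime factors. This accounts for all exceptional primes below.

(a) The point $x$ reduces into $U$ for almost all $p$. Whenever it does, its rational preimage also reduces, because $\pi$ is finite. Then $f_p(x)=\delta_p/2$. For the other primes, $f_p(x)=0$.

(b) This follows from (3) and (11).

(c) If $c\not\equiv0\pmod p$, then (2) gives $u_p^-(c)\ll p^{-1}$.

Let $\Xi_0(x)$ be a nonzero coefficient of $\Xi(x,z)$, viewed as a polynomial in $z$. Suppose that $p\nmid\Xi_0(x)$, and put $g(z)=\sum_{t\in\mathbb F_p}f_p(z+tx)$. By (11), $g(z)\ll p^{1/2}$ for all but $O(p^n)$ vectors $z$. Also $|g|\le p$ everywhere. Thus $\sum_zg(z)^2\ll p^{n+2}$.

Since $\hat g(c)=p^{n+1}1_{c\cdot x=0}f_p^-(c)$, Parseval's identity gives
$$\sum_{c\cdot x=0}f_p^-(c)^2\ll p.$$
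Together with (2) and $\sum_cf_p^-(c)^2\le p^2$, this gives $u_p^+(x)\ll p^{-1}$.

(d) Let $\Gamma\subset\mathbb Z^{n+1}$ be the primitive rank two lattice of the line. Then
$$\sum_{c\in\Gamma/p\Gamma}\hat f_p(c)=p^2\sum_{x\perp\Gamma\ (\mathrm{mod}\ p)}f_p(x)=0,$$
because $f_p$ vanishes on the base locus. ∎

## 6. Proof of Theorem 1

We use the data of Proposition 6. Implied multiplicative constants may depend on $\pi$, and $X$ is large in terms of $\pi$. Put
$$\beta=80n,\qquad\theta=1/\beta,\qquad k=\lceil(\beta+2)\log(2\ell)\rceil,\qquad Y=\ell^{A_1},\qquad T=XY.$$
The constant $A_1\ge5(\beta+2)$ will be chosen in terms of $n$ alone. We may assume that $\log_2T\le2\ell$. Exponents written $O_n(1)$ do not depend on $A_1$. In particular, the factor $A^k$ in Lemma 3 is $\ell^{O_n(1)}$.

Let $\mathcal I$ consist of the types $I$ with $\#I\le k$ such that every $m\in I$ satisfies
$$2^m\ge\ell^5,\qquad2^{\beta m}\prod_{j\in I,\ j\ge m}2^j\le T.\tag{12}$$
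This family is closed under taking subsets, and its members have norm at most $T$.

**Lemma 7.** *(i) If $I\in\mathcal I$ has norm $Q$ and $1\le R\le Q$, then some $I'\subset I$ satisfies $R(Q/T)^\theta\le\|I'\|\le R$.*

*(ii) There is a level $Q\ge X$ such that*
$$\sum_{I\in\mathcal I,\ \|I\|=Q}\ \prod_{m\in I}\frac1m\ge\ell^{-O_n(1)}.$$

*Proof.* (i) By (12), each $m\in I$ satisfies
$$2^m\le(T/Q)^\theta\prod_{j\in I,\ j<m}2^j.$$
Add the elements of $I$ in increasing order. By induction, consecutive norms of subsets have ratio at most $(T/Q)^\theta$. These norms run from $1$ to $Q$, which proves (i).

(ii) Start with $r_0=\log_2T$. While $r_{i-1}>\log_2Y$, choose an integer
$$m_i\in\Big(\frac{r_{i-1}}{\beta+2},\frac{r_{i-1}}{\beta+1}\Big]$$
and put $r_i=r_{i-1}-m_i$. Then $r_i<\frac{\beta+1}{\beta+2}r_{i-1}$. So the $m_i$ strictly decrease, and the process stops within $k$ steps. The resulting type satisfies (12) and has norm at least $T/Y=X$.

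At each step, the sum of $1/m_i$ over the available choices is at least $1/(2\beta+4)$. So these types have total weight at least $(2\beta+4)^{-k}$. There are $O(\ell)$ levels, and (ii) follows by the pigeonhole principle. ∎

### Pointwise savings

Let $2^m\ge\ell^5$. Under the conditions of Proposition 6(b) and (c), and using (4) for the exceptional primes, we have
$$\sum_{p\in\mathcal P_m}|f_p^-|\ll2^{m/2}+\ell,\qquad\sum_{p\in\mathcal P_m}|u_p^\pm|\ll\ell.$$
For large $X$ these sums are at most $2^{2m/3}$ and $2^{m/4}$ respectively. Hence, for $J\in\mathcal I$ and $0<|x|,|c|\le X$,
$$|F_J^-(c)|\le\|J\|^{2/3}\quad\text{if }[c]\notin Z,\tag{13}$$
and
$$U_J^-(c)\le\|J\|^{1/4},\qquad U_J^+(x)\le\|J\|^{1/4}\quad\text{if }\Xi_0(x)\ne0.\tag{14}$$

Insert (14) into Lemma 3, with $1\le Q\le B\le X$. The polynomial $\Xi_0$ has $O(C_J^n)$ nonzero integer zeros of norm at most $C_J$. By (5), these contribute $O(\ell)$ to the sum over $J$. For the other vectors, use $Q/\|J\|\ge C_J$ and $\sum_J\|J\|^{-1/4}\ll1$. We obtain
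$$M^\pm(B,Q)\le\ell^{O_n(1)}\Big((B/Q)^n+\sup_{K\ge1}K^{-1/2}\mu^\mp\big(Q^2/(BK)\big)\Big).\tag{15}$$

### The contraction

Put $\eta_+=1/32$ and $\eta_-=\eta_+/(1+4\theta)$. Then $\eta_\pm\ge1/40=2n\theta$. Define the finite quantities
$$\mathcal D^\pm=\sup_{1\le B\le X}(T/B)^{-\eta_\pm}\mu^\pm(B).$$
We claim that there is $\mathcal L=\ell^{O_n(1)}\geq 1$ such that, for $1\le B\le X$ and $y=T/B$,
$$\mu^+(B)\le\mathcal L\big(y^{1/40}+\mathcal D^-y^{(1+4\theta)\eta_-}\big),\tag{16}$$
$$\mu^-(B)\le\mathcal L\big(y^{1/40}+\mathcal D^+y^{(1+4\theta)\eta_+-\theta/2}\big).\tag{17}$$

If $B<y^\theta$, both follow from $\mu^\pm(B)\ll B^n$. So suppose that $B\ge y^\theta$, and let $\Lambda^\pm$ have level $Q\ge B$.

Apply Lemma 7(i) with $R=By^{-\theta}$, and then Lemma 4 with $J(I)=I\setminus I'$. Since $T/Q\le y$, the resulting levels $Q'=Q/\|J\|$ satisfy
$$By^{-2\theta}\le Q'\le By^{-\theta},\qquad\|J\|\ge y^\theta.$$
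If $C=Q'^2/(BK)$ with $K\ge1$, then $C\le X$ and $T/C\le y^{1+4\theta}K$. As $\eta_\pm<\frac12$, (15) gives
$$M^\pm(B,Q')\le\ell^{O_n(1)}\big(y^{1/40}+\mathcal D^\mp y^{(1+4\theta)\eta_\mp}\big).\tag{18}$$
Together with (7), this proves (16).

For (17), we split the vectors $c$ with $0<|c|\le B$ into three sets.

*Vectors outside $Z$.* By (5),
$$\sum_{\|J\|\ge y^\theta}\|J\|^{-1/3}\ll y^{-\theta/4}.$$
So (6), (13) and Minkowski's inequality give
$$B^{-1}\sum_{[c]\notin Z}|\Lambda^-(c)|^2\ll y^{-\theta/2}\max_{Q'}M^-(B,Q').$$
By (18), this is acceptable for (17).

*Vectors on $Z$ but on none of its $\mathbb Q$-lines.* A geometrically integral projective curve of degree $j$ has $O(H^{2/j})$ rational points of height at most $H$ [18]. Components that are points, or are geometrically reducible, have finitely many rational points. So there are $O(H)$ relevant projective points of height at most $H$. Allowing for multiples, there are $O(B\ell)$ vectors $c$. Since $|\Lambda^-|\le1$, they contribute $O(\ell)$ to $\mu^-(B)$.

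*Vectors on a $\mathbb Q$-line of $Z$.* Let $\Gamma$ be the primitive rank two lattice of the line. Write $c=jc'$ with $j\geq 1$ and $c'\in\Gamma$ primitive. Then $\Lambda^-(jc')=\Lambda_{(j)}^-(c')$, where $\Lambda_{(j)}$ is the amplifier obtained by setting $\alpha_p=0$ for $p\mid j$.

Fix $j\le B$ and put $H=B/j$. Apply Lemma 7(i) with $R=H$, and then (7). At the cost of a factor $O(\ell^2)$, this replaces $\Lambda_{(j)}$ by an amplifier of level $Q''\in[Hy^{-\theta},H]$. Such an amplifier has the form $\sum_{q\le H}b_qf_q^-$ with $\sum|b_q|^2\le1/Q''$.

By Proposition 6(d), we can apply Proposition 5 in a fixed basis of $\Gamma$, taking $\phi_p=0$ for $p\notin\mathcal P$. This gives
$$\sum_{\substack{c'\in\Gamma\text{ primitive}\\|c'|\le H}}|\Lambda_{(j)}^-(c')|^2\ll\ell^4Hy^\theta.$$
Summing over $j\le B$, the line contributes $O(\ell^5y^\theta)$ to $\mu^-(B)$. This completes the proof of (17).

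We have $(1+4\theta)\eta_-=\eta_+$ and
$$(1+4\theta)\eta_+-\eta_-\le8\theta\eta_+=\theta/4.$$
Since $y\ge Y$, the bounds (16) and (17) imply
$$\mathcal D^+\le\mathcal L(1+\mathcal D^-),\qquad\mathcal D^-\le\mathcal L(1+Y^{-\theta/4}\mathcal D^+).$$
Choose $A_1=A_1(n)$ so that $Y^{\theta/4}\ge2\mathcal L^2$. Then $\mathcal D^+\le4\mathcal L^2$, and so
$$\mu^+(X)\le4\mathcal L^2Y^{1/32}.\tag{19}$$

### Conclusion

Take the level $Q\ge X$ from Lemma 7(ii). Let $\Lambda^+$ be the amplifier of that level with all $b_I=\alpha_p=1$.

Let $x$ be primitive with $|x|\le X$ and $[x]\in\pi(V(\mathbb Q))$. By Proposition 6(a) and the density of $\mathcal P$, there is $c_0=c_0(d)\in(0,1]$ such that
$$\sum_{p\in\mathcal P_m}f_p(x)\ge c_0\frac{2^m}m\qquad(2^m\ge\ell^5).$$
Therefore
$$\Lambda^+(x)\ge c_0^k\sum_{I\in\mathcal I,\ \|I\|=Q}\ \prod_{m\in I}\frac1m\ge\ell^{-O_{n,d}(1)}.$$
Squaring, summing over $x$ and using (19), we conclude that
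$$N(\pi(V(\mathbb Q)),X)\le\ell^{O_{n,d}(1)}X^n\mu^+(X)\ll X^n(\log X)^{\gamma(n,d)}.\qquad∎$$
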